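\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\kbar}{\overline{k}}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nrd}{Nrd}

\title{Linear spaces and $p$-adic points on intersections of quadrics}
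\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an intersection of $r$ quadrics over a $p$-adic field has a rational point if it contains a linear space of dimension $2r$ over an algebraic closure. This bound is sharp for every $r$ and every $p$-adic field.
\end{abstract}

\maketitle

\section{Introduction}

A system $Q=(Q_1,\dots,Q_r)$ of quadratic forms in $N$ variables over a field $k$ is \defi{isotropic} if the forms have a common zero in $k^N-\{0\}$, and \defi{anisotropic} otherwise. Its \defi{geometric isotropy index} $w(Q)$ is the largest dimension of a vector subspace of $\kbar^N$ on which all of the forms vanish. Thus $w(Q)-1$ is the largest dimension of a linear space on $X_{\kbar}$, where $X\subset\PP^{N-1}_k$ is the intersection of the corresponding quadrics.

Suppose that $k$ is a $p$-adic field, that is, a finite extension of $\Q_p$. Taking $r$ copies of the norm form of the quaternion division algebra over $k$, in disjoint sets of variables, gives an anisotropic system with $N=4r$ and $w(Q)=2r$. Artin's conjecture for systems of quadratic forms asserts that no anisotropic system has a larger value of $N$. We prove that no anisotropic system has a larger value of $w(Q)$.

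\begin{theorem}\label{thm:Main}
Let $k$ be a $p$-adic field and let $X\subset\PP^n_k$ be an intersection of $r\ge1$ quadrics. If $X_{\kbar}$ contains a linear space of dimension $2r$, then $X(k)\neq\emptyset$. More generally, if $X_{\kbar}$ contains a linear space of dimension $(m+2)r$ for some $m\ge 0$, then $X$ contains a linear space of dimension $m$ defined over $k$.
\end{theorem}

There is no hypothesis on the residue field of $k$, on the singularities of $X$, or on the field of definition of the given linear space. The theorem implies the following cases of Artin's conjecture.

\begin{cor}\label{cor:Artin}
Let $Q$ be a system of $r$ quadratic forms in $N>4r$ variables over a $p$-adic field $k$. Then $Q$ is isotropic if one of the following conditions holds:
\begin{enumerate}
\item\label{case:half} the forms vanish on a common subspace of $\kbar^N$ of dimension at least $N/2$;
\item\label{case:aut} some $g\in\GL_N(\kbar)$ preserves every $Q_j$ and has neither $1$ nor $-1$ as an eigenvalue;
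\item\label{case:twist} $Q(x,y)=Q'(x)-Q''(y)$, where $Q'$ and $Q''$ are systems in $N/2$ variables over $k$ that differ by an invertible linear substitution over $\kbar$.
\end{enumerate}
\end{cor}

The quaternion norm form represents every element of $k$. Our second result shows that the corresponding statement holds for all systems that are extremal for Theorem~\ref{thm:Main}.

\begin{theorem}\label{thm:Surj}
Let $Q$ be an anisotropic system of $r$ quadratic forms in $N$ variables over a $p$-adic field $k$. If $w(Q)=2r$, then the map $Q\colon k^N\to k^r$ is surjective.
\end{theorem}

These results do not settle Artin's conjecture. When $r$ is large, a general system in $4r+1$ variables has much smaller geometric isotropy index than our theorems require, and we prove nothing about such a system (see Section~\ref{sec:limits}).

\subsection{Zeros of systems of $p$-adic quadratic forms}

The analogue of Artin's conjecture over $\F_q((t))$ is a theorem of Lang \cite{Lang}. Over $p$-adic fields, the case $r=1$ is due to Hasse and the case $r=2$ to Demyanov \cite{Demyanov}. Birch and Lewis \cite{BL} and Schuur \cite{Schuur} treated $r=3$ when the residue field has at least $11$ elements. For fixed $r$, Ax and Kochen \cite{AK} proved the conjecture over $\Q_p$ for all but finitely many $p$. Heath-Brown \cite{HB} proved it over every $p$-adic field whose residue field has at least $(2r)^r$ elements, by finding a smooth point on the reduction of a minimal model.

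Without a condition on the residue field, Leep \cite{Leep84} and Martin \cite{Martin} showed that roughly $2r^2$ variables suffice. Leep \cite{Leep13} also deduced from Heath-Brown's theorem that a system in more than $4r$ variables has a zero over an extension of odd degree. Springer's theorem does not extend to systems of three or more forms, so this does not produce a zero over $k$. In contrast, Corollary~\ref{cor:Artin} gives zeros over $k$ itself at Artin's bound, for all $r$ and $k$, at the price of a geometric hypothesis.

\subsection{Outline of the proofs of Theorems~\ref{thm:Main} and~\ref{thm:Surj}}

Restriction of scalars reduces both theorems to the case $k=\Q_p$. We then adapt the argument of Chevalley and Warning \cite{Chevalley,Warning}. That argument expresses the characteristic function of the set of solutions in terms of a class of functions whose sums over all points are known to be divisible by $p$. We need a class of functions on $(\Z/p^n\Z)^N$ that plays this role for all $n$ at once.

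In Section~\ref{sec:pdiv} we obtain such a class from the classification of $p$-divisible groups by Scholze and Weinstein \cite{SW}. A subspace $W$ of dimension $w$, defined over an arbitrary finite extension of $\Q_p$, determines a $p$-divisible group $G$ of dimension $w$ with Tate module $\Z_p^N$. Regular functions on $G[p^n]$ have sums divisible by $p^{nw}$. If a quadratic form vanishes on $W$, then the Weil pairing shows that its composition with an additive character modulo $p^n$ is one of these functions.

In Section~\ref{sec:congruences} we study the characteristic function of the congruence $Q(x)\equiv0\pmod{p^{2a}}$. It becomes regular after multiplication by $p^{2ar}$. If $Q$ is anisotropic, however, it differs little from the characteristic function of $p^a\Z_p^N$, and we show that it then requires a denominator of valuation at least $aw-O(1)$. In Section~\ref{sec:proofs} we let $a$ tend to infinity and conclude that $w\le 2r$. If $Q$ omits a value, the first estimate can be improved by a positive multiple of $a$, which gives $w<2r$. Section~\ref{sec:complements} contains examples and explains the relation to Artin's conjecture.

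\subsection*{Notation}

All fields have characteristic $0$ from now on, and $\kbar$ denotes an algebraic closure of $k$. A subspace is \defi{totally isotropic} for $Q$ if every $Q_j$ vanishes on it. We write $B_j$ for the symmetric bilinear form with $B_j(x,x)=Q_j(x)$. Then $W$ is totally isotropic if and only if $B_j(W,W)=0$ for all $j$.

Let $C$ be the completion of $\overline{\Q}_p$, let $\OO$ be its valuation ring, and let $v$ be the valuation with $v(p)=1$. We fix primitive $p^n$-th roots of unity $\zeta_n\in\OO$ with $\zeta_{n+1}^p=\zeta_n$, and use them to identify $\Z_p(1)$ with $\Z_p$. If $\zeta$ has order $p^n$ with $n\ge1$, then $v(1-\zeta)=1/\varphi(p^n)$, where $\varphi$ is Euler's function.

\section{Functions on $p$-divisible groups}\label{sec:pdiv}

\subsection{The group attached to a subspace}

Let $G$ be a $p$-divisible group over $\OO$, with Tate module $T(G)=\varprojlim G[p^n](C)$ and dual $G^\vee$. The Weil pairings
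\[
e_n\colon G[p^n]\times G^\vee[p^n]\longrightarrow\mu_{p^n}
\]
are morphisms of $\OO$-schemes. They identify $T(G^\vee)$ with $\Hom(T(G),\Z_p)$ in such a way that $e_n(x,y)=\zeta_n^{y(x)}$. The Hodge--Tate map $\alpha_G$ fits into an exact sequence
\[
0\longrightarrow \Lie(G)\otimes_\OO C\longrightarrow T(G)\otimes_{\Z_p}C\xrightarrow{\ \alpha_G\ }\omega_{G^\vee}\otimes_\OO C\longrightarrow0,
\]
whose first map is the transpose of $\alpha_{G^\vee}$. This is due to Tate \cite{Tate} over discretely valued fields and to Fargues \cite{Fargues} over $\OO$. Set $W(G):=\ker\alpha_G$. Exactness gives
\begin{equation}\label{eq:duality}
\dim_C W(G)=\dim G\qquad\text{and}\qquad W(G^\vee)=W(G)^\perp.
\end{equation}

\begin{theorem}[{Scholze--Weinstein \cite[Theorem B]{SW}}]\label{thm:SW}
The functor $G\mapsto(T(G),W(G))$ is an equivalence from the category of $p$-divisible groups over $\OO$ to the category of pairs $(T,W)$, where $T$ is a free $\Z_p$-module of finite rank and $W\subset T\otimes_{\Z_p}C$ is a $C$-subspace. A morphism $(T,W)\to(T',W')$ is a $\Z_p$-linear map $T\to T'$ whose extension to $C$ carries $W$ into $W'$.
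\end{theorem}

For the rest of this section, let $T=\Z_p^N$, let $W\subset C^N$ be a subspace of dimension $w$, and let $G$ be the corresponding $p$-divisible group. By \eqref{eq:duality}, $G^\vee$ has dimension $N-w$.

Let $A_n$ be the coordinate ring of $G[p^n]$. It is a free $\OO$-module of rank $p^{nN}$. The generic fiber of $G[p^n]$ is the constant group $T/p^nT$, so $A_n\otimes_\OO C$ is the ring of all functions $T/p^nT\to C$. We regard $A_n$ as a subring of this ring. Pulling back to $T$ gives inclusions $A_l\subset A_n$ for $l\le n$.

\begin{lemma}\label{lem:levels}
Let $1\le l\le n$.
\begin{enumerate}
\item\label{it:descend} If $f\in A_n$ is invariant under translation by $p^lT$, then $f\in A_l$.
\item\label{it:bump} There is a nonzero $c_l\in\OO$, independent of $n$, and a function $g\in A_n$ such that $g(0)=c_l$ and $g$ vanishes at all other points of $p^{n-l}T/p^nT$.
\end{enumerate}
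\end{lemma}

\begin{proof}
\textbf{\eqref{it:descend}:} The inclusion $A_l\subset A_n$ corresponds to $p^{n-l}\colon G[p^n]\to G[p^l]$, which is faithfully flat. Hence $A_l\cap cA_n=cA_l$ for every $c\in\OO$. By assumption $f\in A_l\otimes C$, so $cf\in A_l$ for some nonzero $c\in\OO$. Then $cf\in cA_l$, and so $f\in A_l$.

\textbf{\eqref{it:bump}:} The characteristic function of the origin of $G[p^l](C)$ lies in $A_l\otimes C$, so its product with some nonzero $c_l\in\OO$ is regular on $G[p^l]$. Now $G[p^l]$ is a closed subscheme of the affine scheme $G[p^n]$, with set of $C$-points $p^{n-l}T/p^nT$. We may take $g$ to be any lift of this regular function to $A_n$.
\end{proof}

\subsection{Sums of regular functions}

The next lemma is a form of Tate's computation of the discriminant of $G[p^n]$ \cite[Proposition 2]{Tate}; see also \cite[Appendice]{Raynaud}. Since $\OO$ is not noetherian, we include a proof, which is the usual argument with Fitting ideals.

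\begin{lemma}\label{lem:sum}
For every $f\in A_n$, we have $\displaystyle\sum_{x\in T/p^nT}f(x)\in p^{nw}\OO$.
\end{lemma}

\begin{proof}
Let $A'$ be the coordinate ring of $G^\vee[p^n]$. Let $\epsilon\colon A'\to\OO$ be evaluation at the origin, and let $I=\ker\epsilon$. The cotangent module of $G^\vee[p^n]$ is (see \cite[Chapter II, \S3.3]{Messing})
\[
I/I^2\simeq\omega_{G^\vee}/p^n\omega_{G^\vee}\simeq(\OO/p^n\OO)^{N-w}.
\]
Choose an $\OO$-basis $u_1,\dots,u_s$ of $I$. The submodule $I^2$ is finitely generated over the valuation ring $\OO$, so it is free. By the displayed isomorphism it has a basis $\sum_j m_{ij}u_j$, for $1\le i\le s$, with $\det(m_{ij})=p^{n(N-w)}$. As these elements lie in $I^2$, we can also write them as $\sum_j b_{ij}u_j$ with $b_{ij}\in I$. By Cramer's rule, the element $\eta:=\det(m_{ij}-b_{ij})\in A'$ satisfies
\[
\eta I=0\qquad\text{and}\qquad\epsilon(\eta)=p^{n(N-w)}.
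\]
In particular, $\eta$ vanishes at every nonzero point of $G^\vee[p^n](C)$.

By Cartier duality, $A'=\Hom_\OO(A_n,\OO)$. So there are $\eta_x\in C$ with
\[
\langle\eta,f\rangle=\sum_{x\in T/p^nT}\eta_xf(x)\qquad\text{for all }f\in A_n\otimes C,
\]
and this number lies in $\OO$ when $f\in A_n$. The points of $G^\vee[p^n](C)$ are the characters $\chi$ of $T/p^nT$, and the value of $\eta$ at $\chi$ is $\langle\eta,\chi\rangle$. Thus $\sum_x\eta_x\chi(x)$ equals $p^{n(N-w)}$ if $\chi$ is trivial and $0$ otherwise. Fourier inversion gives $\eta_x=p^{-nw}$ for all $x$, which proves the lemma.
\end{proof}

\subsection{Quadratic characters}

\begin{lemma}\label{lem:character}
Let $B\colon T\times T\to\Z_p$ be a bilinear form whose extension to $C^N$ satisfies $B(W,W)=0$. Then the function $x\mapsto\zeta_n^{B(x,x)}$ lies in $A_n$ for every $n\ge1$.
\end{lemma}

\begin{proof}
The linear map $T\to\Hom(T,\Z_p)$ given by $y\mapsto B(\,\cdot\,,y)$ carries $W$ into $W^\perp$. By \eqref{eq:duality} and Theorem~\ref{thm:SW}, it is induced by a homomorphism $\lambda\colon G\to G^\vee$ over $\OO$. The composition
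\[
G[p^n]\xrightarrow{\ (\mathrm{id},\lambda)\ }G[p^n]\times G^\vee[p^n]\xrightarrow{\ e_n\ }\mu_{p^n}
\]
is a morphism of $\OO$-schemes that sends $x\in T/p^nT$ to $\zeta_n^{B(x,x)}$. The required element of $A_n$ is the pullback of the coordinate on $\mu_{p^n}$.
\end{proof}

\section{Quadratic congruences}\label{sec:congruences}

In this section $Q=(Q_1,\dots,Q_r)$ is a system of quadratic forms in $N$ variables over $\Q_p$ whose bilinear forms $B_j$ take values in $\Z_p$ on $T=\Z_p^N$. We fix a totally isotropic subspace $W\subset C^N$ of dimension $w$, and let $A_n$ be the rings attached to $(T,W)$ in Section~\ref{sec:pdiv}. For $a\ge1$, define a function $f_a$ on $T/p^{2a}T$ by
\[
f_a(x)=\begin{cases}1&\text{if }Q(x)\equiv0\pmod{p^{2a}},\\0&\text{otherwise.}\end{cases}
\]
We bound the denominator of $f_a$ with respect to $A_{2a}$ from above and from below.

\subsection{An upper bound}

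For $b\in(\Z/p^{2a}\Z)^r$, set $\psi_b(x):=\zeta_{2a}^{\,b_1Q_1(x)+\dots+b_rQ_r(x)}$.

\begin{lemma}\label{lem:upper}
Every $\psi_b$ lies in $A_{2a}$. Consequently, $p^{2ar}f_a\in A_{2a}$.
\end{lemma}

\begin{proof}
Lift $b$ to $\Z_p^r$ and apply Lemma~\ref{lem:character} to $\sum_jb_jB_j$. Orthogonality of characters gives $\sum_b\psi_b=p^{2ar}f_a$.
\end{proof}

\subsection{A lower bound for anisotropic systems}

\begin{lemma}\label{lem:small}
Let $R$ be an anisotropic system of quadratic forms in $M$ variables with coefficients in $\Z_p$. There is an integer $e\ge1$ such that, for all $a\ge e$ and $x\in\Z_p^M$,
\[
R(x)\equiv0\pmod{p^{2a}}\quad\Longrightarrow\quad x\in p^{a-e}\Z_p^M.
\]
\end{lemma}

\begin{proof}
The set of primitive vectors is compact and $R$ does not vanish on it. So there is an $e\ge1$ such that $\min_jv(R_j(x_0))\le2e$ for all primitive $x_0$. If $x=p^ix_0$ satisfies the congruence, then $2i+2e\ge2a$.
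\end{proof}

\begin{prop}\label{prop:lower}
Suppose that $Q$ is anisotropic. There is a real number $\kappa$ such that, for all sufficiently large $a$ and all $h\in C^\times$,
\[
hf_a\in A_{2a}\quad\Longrightarrow\quad v(h)\ge aw-\kappa.
\]
\end{prop}

\begin{proof}
Let $e$ be given by Lemma~\ref{lem:small} for $R=Q$, and let $a\ge e$. Then $f_a$ is supported on $p^{a-e}T$. For $x\in p^{a-e}T$ and $y\in p^{a+e}T$, we have
\[
Q_j(x+y)-Q_j(x)=2B_j(x,y)+Q_j(y)\equiv0\pmod{p^{2a}}.
\]
Therefore $f_a$ is invariant under translation by $p^{a+e}T$. If $hf_a\in A_{2a}$, then Lemma~\ref{lem:levels}\eqref{it:descend} shows that $hf_a\in A_{a+e}$.

Now apply Lemma~\ref{lem:levels}\eqref{it:bump} with $n=a+e$ and $l=2e$. We obtain a function $g\in A_{a+e}$ with $g(0)=c_{2e}$ that vanishes at all other points of $p^{a-e}T/p^{a+e}T$. The product $hf_ag\in A_{a+e}$ takes the value $hc_{2e}$ at the origin and vanishes elsewhere on $T/p^{a+e}T$. By Lemma~\ref{lem:sum},
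\[
v(h)+v(c_{2e})\ge(a+e)w.
\]
Since $c_{2e}$ does not depend on $a$, we may take $\kappa=v(c_{2e})$.
\end{proof}

\subsection{A better upper bound for systems that omit a value}

\begin{prop}\label{prop:omit}
Suppose that $Q$ is anisotropic and that $Q\colon\Q_p^N\to\Q_p^r$ is not surjective. There is an integer $e'$ such that, for every $a>e'$, some $h\in C^\times$ satisfies
\[
hf_a\in A_{2a}\qquad\text{and}\qquad v(h)\le 2ar-\frac{a-e'}{4}.
\]
\end{prop}

\begin{proof}
Let $c\in\Q_p^r$ lie outside the image of $Q$. After multiplying $c$ by an even power of $p$, we may assume that $c\in\Z_p^r$. The system $R(x,t):=Q(x)-t^2c$ in $N+1$ variables is anisotropic: a zero with $t\ne0$ would give $Q(x/t)=c$, and a zero with $t=0$ has $x=0$. Let $e'$ be given by Lemma~\ref{lem:small} for $R$.

Fix $a>e'$ and write $\zeta=\zeta_{2a}$. For $b\in(\Z/p^{2a}\Z)^r$, let $n(b)$ be the least nonnegative residue of $-\sum_jb_jc_j$ modulo $p^{2a}$. By Lemma~\ref{lem:upper}, we can form the polynomial
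\[
F(z):=\sum_b\psi_b\,z^{n(b)}\in A_{2a}[z].
\]
For $s\in\Z/p^{2a}\Z$, orthogonality of characters shows that $F(\zeta^s)$ is $p^{2ar}$ times the characteristic function of the congruence $Q(x)\equiv sc\pmod{p^{2a}}$. In particular, $F(1)=p^{2ar}f_a$. Moreover, by the choice of $e'$, we have $F(\zeta^s)=0$ for all $s$ in the set
\[
S:=\{\,t^2\bmod p^{2a}\;:\;t\in\Z_p,\ v(t)<a-e'\,\}.
\]
Note that $0\notin S$.

Expand $F$ in an $\OO$-basis of $A_{2a}$. Each coordinate is a polynomial over $\OO$ that vanishes at the distinct elements $\zeta^s$ with $s\in S$. Hence the monic polynomial $\prod_{s\in S}(z-\zeta^s)$ divides $F$ in $A_{2a}[z]$. Evaluating the quotient at $z=1$ shows that
\[
hf_a\in A_{2a}\qquad\text{for}\qquad h:=p^{2ar}\prod_{s\in S}(1-\zeta^s)^{-1}.
\]

It remains to estimate $v(h)$. Let $0\le i<a-e'$. The elements of $S$ of valuation $2i$ are the classes $p^{2i}u$, where $u$ is a square in $(\Z/p^{2a-2i}\Z)^\times$. The squares have index at most $4$ in this group, so there are at least $\varphi(p^{2a-2i})/4$ such elements. For each of them, $\zeta^s$ has order $p^{2a-2i}$, so $v(1-\zeta^s)=1/\varphi(p^{2a-2i})$. Summing over $i$ gives $\sum_{s\in S}v(1-\zeta^s)\ge(a-e')/4$.
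\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\subsection{The basic inequality}

\begin{prop}\label{prop:inequality}
Let $Q$ be an anisotropic system of $r$ quadratic forms in $N$ variables over a $p$-adic field $k$. Then $w(Q)\le2r$. The inequality is strict if $Q\colon k^N\to k^r$ is not surjective.
\end{prop}

\begin{proof}
First suppose that $k=\Q_p$. After multiplying $Q$ by a power of $p$, we are in the setting of Section~\ref{sec:congruences}, with $w=w(Q)$. Lemma~\ref{lem:upper} and Proposition~\ref{prop:lower} give $2ar\ge aw-\kappa$ for all large $a$, so $w\le2r$. If $Q$ is not surjective, then Propositions~\ref{prop:lower} and~\ref{prop:omit} give
\[
2ar-\frac{a-e'}{4}\ge aw-\kappa
\]
for all large $a$, so $w\le2r-\frac14$.

In general, let $d=[k:\Q_p]$. Choosing a $\Q_p$-basis of $k$ turns the map $Q\colon k^N\to k^r$ into a system $\widetilde Q$ of $dr$ quadratic forms in $dN$ variables over $\Q_p$. This system is anisotropic, and it is surjective if and only if $Q$ is. Under the decomposition
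\[
k\otimes_{\Q_p}\overline{\Q}_p\simeq\prod_{\sigma\colon k\hookrightarrow\overline{\Q}_p}\overline{\Q}_p,
\]
the map $\widetilde Q$ becomes the product of the $d$ conjugate maps $Q^\sigma\colon\overline{\Q}_p^{\,N}\to\overline{\Q}_p^{\,r}$. Each $\sigma$ extends to an isomorphism $\kbar\simeq\overline{\Q}_p$, so each $Q^\sigma$ has a totally isotropic subspace of dimension $w(Q)$. The product of these subspaces is totally isotropic for $\widetilde Q$. Therefore
\[
d\,w(Q)\le w(\widetilde Q)\le 2dr,
\]
and the second inequality is strict if $Q$ is not surjective.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main}}

Let $Q$ be a system of $r$ forms on $V=k^{n+1}$ that defines $X$. By hypothesis, there is a totally isotropic subspace $W\subset V_{\kbar}$ of dimension $w=(m+2)r+1$. Let $U\subset V$ be a totally isotropic subspace defined over $k$ of largest possible dimension, and let $u=\dim U\ge0$. We must show that $u\ge m+1$.

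Set $U^\perp:=\{x\in V: B_j(x,U)=0\text{ for all }j\}$. The forms $Q_j$ induce a system on $U^\perp/U$, which is anisotropic by the maximality of $U$. The image $W'$ of $W\cap U^\perp_{\kbar}$ in $(U^\perp/U)_{\kbar}$ is totally isotropic.

Let $i=\dim(W\cap U_{\kbar})$. Every vector of $W$ is orthogonal to $W\cap U_{\kbar}$ for all of the $B_j$. So $W\cap U^\perp_{\kbar}$ is cut out in $W$ by $r(u-i)$ linear equations, and
\[
\dim W'\ge w-r(u-i)-i\ge w-ru.
\]
Proposition~\ref{prop:inequality} gives $\dim W'\le 2r$. Hence $(m+2)r+1\le(u+2)r$, and so $u\ge m+1$.\qed

\subsection{Proof of Corollary~\ref{cor:Artin}}

In case~\eqref{case:half} we have $w(Q)\ge N/2>2r$, so Theorem~\ref{thm:Main} applies. We reduce the other two cases to this one.

In case~\eqref{case:aut}, write $\kbar^N=\bigoplus_\alpha V_\alpha$ as the sum of the generalized eigenspaces of $g$, with $V_\alpha=0$ when $\alpha$ is not an eigenvalue. If $\alpha\beta\ne1$, then $g\otimes g-1$ is invertible on $V_\alpha\otimes V_\beta$. Since $B_j$ is $g$-invariant, it follows that $B_j(V_\alpha,V_\beta)=0$. No eigenvalue is equal to its inverse. From each pair $\{V_\alpha,V_{\alpha^{-1}}\}$, choose a member of largest dimension. The sum of the chosen spaces is totally isotropic of dimension at least $N/2$.

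In case~\eqref{case:twist}, let $\gamma\in\GL_{N/2}(\kbar)$ satisfy $Q'=Q''\circ\gamma$. The graph of $\gamma$ is totally isotropic of dimension $N/2$.\qed

\subsection{Proof of Theorem~\ref{thm:Surj}}

If $Q$ were not surjective, then Proposition~\ref{prop:inequality} would give $w(Q)<2r$, contrary to the hypothesis.\qed

\section{Complements and Remarks}\label{sec:complements}

\subsection{Examples}

\begin{example}\label{ex:sharp}
Let $D$ be the quaternion division algebra over a $p$-adic field $k$, and consider the system $Q_j(x_1,\dots,x_r)=\Nrd(x_j)$ on $D^r$. It is anisotropic. Over $\kbar$, each $Q_j$ becomes the determinant of a $2\times2$ matrix, which vanishes on the two-dimensional space of matrices with zero second column. Thus $X(k)=\emptyset$, while $X_{\kbar}$ contains a linear space of dimension $2r-1$. This shows that the bound $2r$ in Theorem~\ref{thm:Main} cannot be lowered for any $r$ or $k$. The same example shows that the condition $N>4r$ is needed in Corollary~\ref{cor:Artin}\eqref{case:half}.
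\end{example}

\begin{example}
Let $L/k$ be a cyclic extension of $p$-adic fields of degree $d\ge2$, and let $\sigma$ generate its Galois group. Let $\beta_1,\dots,\beta_r$ be arbitrary $L$-bilinear forms on $L^s$, and consider the quadratic forms
\[
Q_j(x)=\Tr_{L/k}\beta_j(x,\sigma x)
\]
on the $k$-vector space $L^s$. Over $\kbar$ this space splits into $d$ summands of dimension $s$, indexed by $\Z/d\Z$. Each $Q_j$ is a sum of bilinear pairings between consecutive summands, so each summand is totally isotropic. By Theorem~\ref{thm:Main}, the system is isotropic whenever $s>2r$.
\end{example}

\begin{remark}
A nondegenerate quadratic form in four variables has geometric isotropy index $2$. So for $r=1$, Theorem~\ref{thm:Surj} shows that every anisotropic quaternary form over $k$ is universal. This is equivalent to Hasse's theorem that every form in five variables is isotropic.
\end{remark}

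\subsection{The relation to Artin's conjecture}

The first assertion of Theorem~\ref{thm:Main} is predicted by Artin's conjecture. To see this we use the following lemma, whose proof is the standard argument for the uniqueness of a maximal destabilizing subspace.

\begin{lemma}\label{lem:unstable}
Let $Q$ be a system of quadratic forms in $N$ variables over a field $k$. If $w(Q)>N/2$, then $Q$ is isotropic.
\end{lemma}

\begin{proof}
Call a pair $(U,U')$ of subspaces of $\kbar^N$ orthogonal if $B_j(U,U')=0$ for all $j$. Let $M$ be the maximum of $\dim U+\dim U'$ over orthogonal pairs, and call a pair that attains it extremal. Then $M\ge2w(Q)>N$.

If $(U_1,U_1')$ and $(U_2,U_2')$ are extremal, then
\[
(U_1\cap U_2,\ U_1'+U_2')\qquad\text{and}\qquad(U_1+U_2,\ U_1'\cap U_2')
\]
are orthogonal pairs whose four dimensions add up to $2M$, so both are extremal. Hence there is an extremal pair $(U_0,U_0')$ such that $U_0$ is contained in the first member of every extremal pair. This property determines $U_0$, so $U_0$ is stable under $\Gal(\kbar/k)$ and is defined over $k$. The pair $(U_0',U_0)$ is also extremal, so $U_0\subset U_0'$ and $U_0$ is totally isotropic. Finally, $\dim U_0\ge M-N>0$.
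\end{proof}

An anisotropic system therefore satisfies $2w(Q)\le N$. Artin's conjecture bounds the right-hand side of this inequality by $4r$, and Theorem~\ref{thm:Main} bounds the left-hand side by $4r$.

\subsection{Systems not covered by our results}\label{sec:limits}

The Grassmannian of $w$-dimensional subspaces of $\kbar^N$ has dimension $w(N-w)$, and vanishing on a given subspace imposes $rw(w+1)/2$ conditions on a system. So a general system of $r$ forms in $N>r$ variables satisfies
\[
w(Q)\le\frac{2N-r}{r+2}.
\]
For $N=4r+1$ this is less than $7$. Lemma~\ref{lem:character} is the only step that uses the hypothesis that $W$ is totally isotropic, and we have no substitute for it in general.

In exactly $4r+1$ variables, Lemma~\ref{lem:unstable} handles the systems with $w(Q)>2r$. Theorem~\ref{thm:Surj} handles the systems $Q'(x)+t^2c$, where $c\in k^r$ and $Q'$ is a system in $4r$ variables with $w(Q')=2r$. It is natural to ask whether the shape of these systems matters.

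\begin{question}
Let $X\subset\PP^{4r}_k$ be an intersection of $r$ quadrics over a $p$-adic field $k$. If $X_{\kbar}$ contains a linear space of dimension $2r-1$, must $X$ have a $k$-point?
\end{question}

\end{document}
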